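\documentclass[12pt, a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, lmodern}
\usepackage[bookmarks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\HH{\mathbb{H}}
\newcommand\Isom{\mathrm{Isom}}
\newcommand\Lip{\operatorname{Lip}}
\newcommand\Cdim{\mathrm{Cdim}}
\newcommand\dd{\mathrm{d}}
\newcommand{\cat}[1]{\mathrm{CAT}(#1)}
\newcommand{\ps}[1]{\langle #1 \rangle}
\newcommand{\abs}[1]{\lvert #1 \rvert}

\title[Representations attaining the conformal dimension]
{Rigidity of $\cat{-1}$ representations attaining the conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

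\begin{abstract}
We show that a convex cocompact representation of a hyperbolic group in the
isometry group of a proper $\cat{-1}$ space either has critical exponent
strictly larger than the conformal dimension of the group, or restricts to a
uniform lattice in a convex copy of a real, complex, quaternionic or
octonionic hyperbolic space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a non-elementary hyperbolic group and $X$ a proper
$\cat{-1}$ space. A representation $\rho:\Gamma\to\Isom(X)$ is convex
cocompact if its orbit maps are quasi-isometric embeddings. Its limit set
carries Bourdon's metric, whose Hausdorff dimension $\delta(\rho)$ is the
critical exponent of $\rho$. We denote by $\Cdim(\Gamma)$ the conformal
dimension of $\partial\Gamma$, that is, the infimum of the Hausdorff
dimensions of the Ahlfors regular metrics quasisymmetric to a visual metric.
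It depends only on $\Gamma$, and $\delta(\rho)\ge\Cdim(\Gamma)$.
We say that $\rho$ is \emph{symmetric} if it acts cocompactly on an invariant
convex subset of $X$ isometric to a rank one symmetric space of non-compact
type, normalized so that its largest sectional curvature is $-1$.

\begin{theorem}\label{th:main}
Let $\rho:\Gamma\to\Isom(X)$ be convex cocompact. Then either
$\delta(\rho)>\Cdim(\Gamma)$ or $\rho$ is symmetric.
\end{theorem}

The two cases exclude each other, by a theorem of Pansu \cite{Pan}. Nothing is
assumed about the topology of $\partial\Gamma$ or the regularity of $X$. In
particular the inequality is strict for every $\rho$ as soon as
$\partial\Gamma$ is not a sphere, or $\Cdim(\Gamma)$ is not an integer.

Special cases of this statement have a long history. Bowen \cite{Bow} proved
it for quasi-Fuchsian groups in $\HH^3$. For uniform lattices of rank one Lie
groups, in dimension at least three, it is due to Hamenst\"adt \cite{Ham90}
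for closed manifolds and to Bourdon \cite{Bou96} for $\cat{-1}$ spaces; see
also Yue \cite{Yue}. Bonk and Kleiner \cite{BK02,BK04} treated the case where
$\delta(\rho)$ is the topological dimension of the limit set, and Kapovich
\cite{Kap} allowed cusps in $\HH^n$. For surface groups it also follows from
domination by Fuchsian representations, obtained in increasing generality by
Deroin and Tholozan \cite{DT}, Daskalopoulos, Mese, Sanders and Vdovina
\cite{DMSV}, and Martin-Baillon \cite{MB}, whose paper is our starting point.
Exponents below $1$ were recently studied by Liu and Wang \cite{LW}.

In the rigidity results above, the model space is known beforehand, either
from the group or from the topological dimension. In Theorem \ref{th:main} it
has to be constructed. For closed Riemannian manifolds, Hamenst\"adt's
hyperbolic rank theorem \cite{Ham91} does this by using the smooth structure.
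Buyalo and Schroeder \cite{BS} recognize rank one boundaries among Ptolemy
spaces, but assume that there are many M\"obius inversions. To our knowledge
the general case was open. The curvature hypothesis cannot be weakened to
Gromov hyperbolicity: the boundaries of right-angled Fuchsian buildings, which
are Menger curves, attain their conformal dimension \cite{BP99}.

We deduce Theorem \ref{th:main} from the following analytic statement.

\begin{theorem}\label{th:PI}
Let $\rho$ be convex cocompact. If its limit set, with Bourdon's metric and
the Hausdorff measure, satisfies a Poincar\'e inequality with some finite
exponent, then $\rho$ is symmetric.
\end{theorem}

Here is an application in which the conformal dimension does not appear. It
plays in dimension three the role that the theorem of Bonk and Kleiner plays
for surface groups.

\begin{corollary}\label{cor:l2}
Suppose that the first $\ell^2$-Betti number of $\Gamma$ vanishes. Then every
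convex cocompact $\rho$ satisfies $\delta(\rho)\ge2$, with equality if and
only if $\rho$ acts cocompactly on a convex copy of $\HH^3$.
\end{corollary}

Indeed, if $\Cdim(\Gamma)<2$ then $\Gamma$ has non-trivial $\ell^2$-cohomology
in degree one \cite{BP03}, hence a positive first $\ell^2$-Betti number. So
$\Cdim(\Gamma)\ge 2$, and $\HH^3$ is the only rank one space with critical
exponent $2$. For example, $\delta(\rho)>2$ for every convex cocompact
representation of a hyperbolic free-by-cyclic group.

Like the proofs of the domination theorems, ours relies on harmonicity, but
our harmonic functions live on the limit set. Send one of its points to
infinity. Cheeger's differentiation theory fills the remaining space with
lines. We prove that the distance to the power $2-\delta(\rho)$ is the Green
function, as it is in the model spaces \cite{Kapl}. On the other hand the
distance is convex along lines; this consequence of the Ptolemy inequality was
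exploited in \cite{FLS,BS}, from which we also borrow the idea of using
Busemann functions as coordinates. Harmonicity and convexity together forbid
lines to branch. The mixed second derivative of the logarithm of the distance
is then, up to a factor, an orthogonal matrix, which we call the transport.
The $\cat{-1}$ inequality shows that it is Lipschitz. Finally it solves a
differential system with constant coefficients, and uniqueness for this system
produces a transitive group of symmetries.

Section \ref{sec:notions} collects the background. In section \ref{sec:charts}
we build the coordinates, and in section \ref{sec:harm} we study harmonic
functions. Section \ref{sec:transport} introduces the transport and section
\ref{sec:proof} proves the theorems, leaving aside two points: the Lipschitz
estimate, proved in section \ref{sec:reg}, and the identification of the
homogeneous model, done in section \ref{sec:rigidity}.

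\section{Notions of M\"obius geometry}
\label{sec:notions}

We fix a convex cocompact representation, through which $\Gamma$ acts. We write
$Z$ for the limit set and $Q=\delta(\rho)$. Constants denoted by $C$, or
implicit in $O(\cdot)$, depend only on $\rho$.

\subsection{Metrics on the limit set}
We refer to \cite{Bou95,BH}. For $m\in X$, Bourdon's metric on $\partial X$ is
$d_m(x,y)=e^{-(x|y)_m}$. The angle at $m$ between the rays to $x$ and $y$
satisfies
\begin{equation}\label{eq:angle}
\sin\left(\tfrac12\angle_m(x,y)\right)\le d_m(x,y)\le 1 .
\end{equation}
Let $d$ be one of these metrics. The Ptolemy inequality \cite{FS} reads
\begin{equation}\label{eq:ptolemy}
\left|\frac{d(x,y)\,d(x',y')}{d(x,y')\,d(x',y)}-1\right|
\le\frac{d(x,x')\,d(y,y')}{d(x,y')\,d(x',y)} .
\end{equation}
The cross-ratios which appear here do not depend on $m$, and a map preserving
them is called M\"obius. The space $(Z,d)$ is Ahlfors $Q$-regular. The action
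of $\Gamma$ on $Z$ is M\"obius, minimal, ergodic for the Hausdorff measure, and
cocompact on distinct triples.

\begin{theorem}[{\cite[Th. 0.1]{Bou96}}]\label{th:bourdon}
Let $\HH$ be a rank one symmetric space whose largest sectional curvature is
$-1$. Every M\"obius embedding $\partial\HH\to\partial X$ extends to an
isometric embedding $\HH\to X$.
\end{theorem}

For $\xi\in Z$ put $Z_\xi=Z\setminus\{\xi\}$ and
\[ d^\xi(x,x')=\frac{d(x,x')}{d(x,\xi)\,d(x',\xi)} . \]
By \eqref{eq:ptolemy} this is a proper metric on $Z_\xi$. It has the same
cross-ratios as $d$. If $D$ is a positive multiple of $d^\xi$ and $y\in Z_\xi$,
we define $D^y$ by the same formula, with $D^y(x,\xi)=1/D(x,y)$. It is a
multiple of $d^y$. The Hausdorff measure of the metric under consideration is
denoted by $\mu$.

A \emph{view} is a triple $(\xi,\eta,D)$, where $\eta\in Z_\xi$ and $D$ is a
positive multiple of $d^\xi$. We think of it as the pointed space
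$(Z_\xi,D,\eta)$. There is a unique point $m$ of the geodesic $(\eta\xi)$ such
that $D=(d_m)^\xi$; we call it the center of the view. Thus views are
parametrized geodesics, and $D\mapsto e^tD$ is the geodesic flow.

The group $\Gamma$ acts cocompactly on views. So any sequence of views
converges, after translating by $\Gamma$ and extracting, and then $D_n/D\to1$
uniformly on compact sets. This is what we mean by \emph{compactness}. In
particular the spaces $Z_\xi$ are uniformly Ahlfors regular, and the blow-ups of
$Z$, or of any $Z_\xi$, are views. The next lemma is a form of the Hopf
argument.

\begin{lemma}\label{lem:stat}
Let $F\ge0$ be a measurable $\Gamma$-invariant function on views. If
$F(\xi,\eta,e^tD)\to0$ as $t\to\infty$ for almost every view, then $F=0$ almost
everywhere.
\end{lemma}

\begin{proof}
The measure $d(\xi,\eta)^{-2Q}\,d\mu(\xi)\,d\mu(\eta)\,dt$ induces a finite
flow-invariant measure on the quotient by $\Gamma$. The integral of
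$\min(F,1)$ is unchanged by the flow and tends to $0$.
\end{proof}

\subsection{Differentiation}
For a Lipschitz function $g$, we write $\Lip g(x)$ for the upper limit of
$\abs{g(x')-g(x)}/d(x,x')$ as $x'\to x$. A Poincar\'e inequality with exponent
$s$ asserts that the mean oscillation of $g$ on a ball of radius $r$ is at most
$Cr$ times the $L^s$ mean of $\Lip g$ on the concentric ball of radius $Cr$.

\emph{From now on, except in section \ref{sub:end}, we assume that $Q>1$ and
that $Z$ satisfies a Poincar\'e inequality.} By compactness the spaces $Z_\xi$
satisfy it uniformly. The following consequences are standard \cite{HK,Che}.
There is a constant $\Lambda\ge1$ such that any two points of a ball $B(x,r)$
are joined by a rectifiable path in $B(x,\Lambda r)$. Moreover, if $g$ is
locally Lipschitz and $\Lip g\le M$ almost everywhere on $B(x,\Lambda r)$, then
$g$ is $\Lambda M$-Lipschitz on $B(x,r)$.

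A \emph{line} in a metric space $Y$ is an isometric embedding $L:\R\to Y$.
Given a map $\varphi$ from $Y$ to a normed space and a unit vector $v$, we call
$L$ a \emph{$v$-line} if $\varphi(L(t))=\varphi(L(0))+tv$ for all $t$.

\begin{theorem}[{\cite{Che}, \cite[Section 7]{CKS}}]\label{th:cheeger}
Up to a null set, $Z$ is a countable union of measurable sets $E$, each with a
Lipschitz map $\psi:Z\to\R^k$, such that the following holds.
\begin{enumerate}
\item Every Lipschitz function $g$ is differentiable at almost every $x\in E$:
there is a unique linear form $\dd_xg$ with
\[ g(x')=g(x)+\dd_xg\,(\psi(x')-\psi(x))+o(d(x,x')) . \]
The formula $\abs{\dd_xg}=\Lip g(x)$ defines a normed space $T_x^*$, with dual
$T_x$.
\item For almost every $x\in E$, let $(Y,\nu,\varphi)$ be a pointed measured
blow-up of $(Z,\mu,\psi-\psi(x))$ at $x$. Then $\varphi:Y\to T_x$ is
$1$-Lipschitz, and for each unit vector $v$ the measure $\nu$ is an integral of
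length measures of $v$-lines.
\end{enumerate}
\end{theorem}

The spaces $T_x$ are natural under bi-Lipschitz maps, and passing from $d$ to
$d^\xi$ rescales their norms. By ergodicity their dimension $k\ge1$ is almost
everywhere constant.

\section{Flat charts}
\label{sec:charts}

\begin{definition}
A \emph{flat chart} of $(Z_\xi,D)$ is a $1$-Lipschitz map $\varphi$ to a normed
space $V$ of dimension $k$ with the following property. For every unit vector
$v$ there is a measure $N_v$ on the set of $v$-lines which is invariant under
time translations, and whose image by $L\mapsto L(0)$ is $\mu$.
\end{definition}

Let $\varphi$ be a flat chart. By the Arzel\`a--Ascoli theorem, every point lies
on a line of the support of $N_v$. Hence $\Lip(\ell\circ\varphi)=\abs{\ell}$
everywhere, for all $\ell\in V^*$. So $\dd_x\varphi:T_x\to V$ is an isometry for
almost every $x$, and we use it to identify these spaces. If $g$ is
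differentiable at $x$, then $\partial_vg(x)=\dd_xg(v)$ is its derivative along
any $v$-line through $x$. The invariance of $N_v$ gives
\begin{equation}\label{eq:div}
\int\partial_vg\,d\mu=0
\end{equation}
for every compactly supported Lipschitz function $g$.

A limit of flat charts along a convergent sequence of views is flat: take weak
limits of the measures $N_v$. The set of points $\xi$ such that $Z_\xi$ has a
flat chart is therefore closed and $\Gamma$-invariant. It is non-empty by
Theorem \ref{th:cheeger}. So every $Z_\xi$ has a flat chart.

We now describe a canonical one. By \eqref{eq:ptolemy}, the function
\[ g_{x,x'}=\log d(\cdot,x)-\log d(\cdot,x') \]
satisfies $\Lip g_{x,x'}(\xi)\le d^\xi(x,x')$. For almost every $\xi$, the
functions $\log d(\cdot,x)$ are thus differentiable at $\xi$ for all $x\ne\xi$,
since this holds for a countable dense set of points $x$. We obtain a
$1$-Lipschitz map
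\[ \varphi_\xi:Z_\xi\to T_\xi^*,\qquad \varphi_\xi(x)=\dd_\xi\log d(\cdot,x) . \]
Up to additive constants, this family is $\Gamma$-equivariant.

\begin{propo}\label{prop:chart}
For almost every $\xi$, the map $\varphi_\xi$ is a flat chart and $T_\xi$ is
Euclidean.
\end{propo}

\begin{proof}
Let $L$ be a line of $(Z_\xi,d^\xi)$, and let $x=L(s)$, $x'=L(s')$. As
$t\to\infty$ we have $d(L(t),\xi)\sim1/t$ and
\[ g_{x,x'}(L(t))-g_{x,x'}(\xi)=\log\frac{t-s}{t-s'}\sim\frac{s'-s}{t} . \]
Hence $\varphi_\xi$ is isometric on every line. There are lines through every
point in every direction, so $\dd_\eta\varphi_\xi$ is an isometry for almost
every $\eta$. By Theorem \ref{th:cheeger}, the blow-ups of $\varphi_\xi$ at
almost every $\eta$ are flat charts.

Consider the views equipped with a $1$-Lipschitz map to a $k$-dimensional
normed space, vanishing at the base point. Modulo $\Gamma$ and linear
isometries they form a compact metrizable space, in which the flat charts are
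closed. Lemma \ref{lem:stat}, applied to the distance from
$\varphi_\xi-\varphi_\xi(\eta)$ (rescaled like the metric) to this closed set,
proves the first assertion.

For the second one, fix any $(Z_\xi,D)$ with a flat chart $\varphi:Z_\xi\to V$.
For almost every $y$, the map
\[ x\mapsto\dd_y\log D(x,\cdot)=\varphi_y(x)-\varphi_y(\xi)\in V^* \]
is a flat chart of $(Z_y,D^y)$. Its differential at almost every $x$ is
therefore $D(x,y)^{-2}B$, where $B:V\to V^*$ is an isometry.

A finite-dimensional normed space has a Euclidean norm $\abs{\cdot}_e$ which is
natural under isometries and compatible with duality: take the geometric mean
of the quadratic form of its John ellipsoid and the dual of that of the dual
space. Thus $\abs{\ps{Bv,v}}\le\abs{v}_e^2$ for every unit vector $v$ of $V$. By
Fubini's theorem,
\[ \abs{\partial_s\partial_t\log D(L(s),L'(t))}\le\abs{v}_e^2\,D(L(s),L'(t))^{-2} \]
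for $N_v\times N_v$-almost every pair of lines, in the sense of distributions
where $L(s)\ne L'(t)$. This passes to the support of $N_v\times N_v$. Taking
$L=L'$ gives $\abs{v}_e\ge1$. So $\abs{\cdot}_e\ge\abs{\cdot}$ on $V$, and also on
$V^*$, which is isometric to $V$. By duality the two norms are equal.
\end{proof}

From now on the target $V$ of a flat chart is Euclidean, and we write
$\nabla g\in V$ for the gradient of $g$.

\section{Harmonic functions}
\label{sec:harm}

In this section $\xi$ is arbitrary, and $\varphi:Z_\xi\to V$ is a flat chart for
a metric $D$. For a locally Lipschitz function $g$ on an open set, we write
$\Delta g=\kappa$ if $\int\ps{\nabla g,\nabla\psi}\,d\mu=-\int\kappa\psi\,d\mu$
for all compactly supported Lipschitz $\psi$. We call $g$ harmonic if
$\Delta g=0$. By \eqref{eq:div}, the coordinates of a flat chart are harmonic.
We set
\[ r_y=D(\cdot,y),\qquad G(r)=\int_1^rt^{1-Q}\,dt . \]

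\subsection{The Green function}

\begin{propo}\label{prop:green}
For every $y\in Z_\xi$, the function $G(r_y)$ is harmonic outside $y$.
Equivalently, $\Delta r_y=(Q-1)\abs{\nabla r_y}^2/r_y$.
\end{propo}

\begin{proof}
Write $f_y=\log r_y$. We must show that
\[ I(y)=\int\left(\ps{\nabla f_y,\nabla\psi}+(Q-2)\,\psi\abs{\nabla f_y}^2\right)d\mu \]
vanishes when $\psi$ is supported in a closed ball $B$ which does not contain
$y$. By \eqref{eq:ptolemy}, the map $y\mapsto\nabla f_y\in L^2(B)$ is locally
Lipschitz outside $B$. Let $y$ move along a $v$-line. For $N_v$-almost every
line and at almost every time, the derivative $\dot f$ of $f_y$ is a coordinate
of a flat chart of $Z_y$. The derivative of $\nabla f_y$ is $\nabla\dot f$, as one
sees by integrating by parts with \eqref{eq:div}. Hence
\begin{align*}
\dot I&=\int\left(\ps{\nabla\dot f,\nabla\psi}
 +2(Q-2)\,\psi\ps{\nabla f_y,\nabla\dot f}\right)d\mu\\
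&=\int\ps{\nabla\dot f,\nabla(\psi\,r_y^{2Q-4})}\,r_y^{4-2Q}\,d\mu .
\end{align*}
The last integral is the Dirichlet pairing of $(Z_y,D^y)$, for which $\dot f$ is
harmonic. So $\dot I=0$. By continuity, $I$ is locally constant outside $B$
along every line of the support of $N_v$.

The Ptolemy inequality shows that the distance to a point is convex along
lines. So one of the two half-lines from $y$ avoids $B$. Since
$\abs{\nabla f_y}\le1/r_y$, the function $I$ tends to $0$ along this half-line.
\end{proof}

Fix a smooth function $\chi$, equal to $0$ on $[0,1]$ and to $1$ on
$[2,\infty)$, with $\chi'>0$ in between. Consider the weights
\[ w_{y,R}=R^{-1}\chi'(r_y/R)\,r_y^{1-Q}\abs{\nabla r_y}^2 . \]
By Proposition \ref{prop:green} their integral $c$ does not depend on $R$, and
so it is positive. By \eqref{eq:ptolemy} we have
$\abs{\nabla r_y-\nabla r_{y'}}\le CD(y,y')/r_y$ far from $y$. Therefore
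\begin{equation}\label{eq:weights}
\lVert w_{y,R}-w_{y',R}\rVert_{L^1}\to0\qquad(R\to\infty),
\end{equation}
and $c$ does not depend on $y$. By compactness it is bounded below independently
of $\xi$. Testing the harmonicity of $G(r_y)$ against $\chi(r_y/R)g$ and letting
$R\to0$, we get
\begin{equation}\label{eq:green}
c\,g(y)=-\int\ps{\nabla g,\nabla G(r_y)}\,d\mu
\end{equation}
for every compactly supported Lipschitz function $g$.

\begin{lemma}\label{lem:rep}
Let $h$ be harmonic on $B(y,4R)$. Then $c\,h(y)=\int h\,w_{y,R}\,d\mu$. Moreover
\[ h=\int G(r_z)\,\kappa(z)\,d\mu(z)\quad\text{on }B(y,R), \]
where $\kappa$ is supported in $\{2R\le r_y\le3R\}$ and
$\int\abs{\kappa}\,d\mu\le CR^{Q-2}\sup\abs{h}$. In particular the Lipschitz
constant of $h$ on $B(y,R)$ is at most $C\sup\abs{h}/R$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:green} to $(1-\chi(r_y/R))h$. The term containing $\nabla h$
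vanishes, because $(1-\chi(r_y/R))\nabla G(r_y)$ is a limit in $L^1$ of gradients
of Lipschitz functions supported in $B(y,3R)$. This is the first formula.

Next let $\psi$ be a smooth function of $r_y/R$, equal to $1$ on $B(y,2R)$ and to
$0$ outside $B(y,3R)$. By Proposition \ref{prop:green},
$\abs{\Delta\psi}\le CR^{-2}$. Applying \eqref{eq:green} to $\psi h$ at the points
of $B(y,R)$, and integrating by parts, gives the second formula with
$c\kappa=2\ps{\nabla h,\nabla\psi}+h\Delta\psi$. The bound on $\kappa$ follows
from Caccioppoli's inequality.
\end{proof}

By this lemma and weak convergence of gradients, a locally bounded sequence of
harmonic functions subconverges to a harmonic function. This also holds along a
convergent sequence of views, since the Dirichlet pairings differ by weights
which tend to $1$. We deduce a weak Harnack inequality. Let $A=4\Lambda$.

\begin{lemma}\label{lem:harnack}
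For every $\varepsilon>0$ there is a constant $C_\varepsilon$ with the following
property. If $h$ is harmonic on $B(y,AR)$, with $h(y)=0$ and $h\ge-a$, then
\[ \sup_{B(y,R)}\abs{h}\le\varepsilon\sup_{B(y,AR)}\abs{h}+C_\varepsilon a . \]
\end{lemma}

\begin{proof}
Otherwise compactness provides a harmonic function $h\ge0$ on a ball $B(y,A)$,
which vanishes at $y$ and is positive at a point of $B(y,2)$. Join this point to
$y$ by a path in $B(y,A)$, and let $z$ be the first zero of $h$ on the path. The
mean value formula of Lemma \ref{lem:rep} shows that $h\abs{\nabla r_z}^2=0$
almost everywhere near $z$. So $r_z$ is locally constant on $\{h>0\}$ near $z$.
Just before the path reaches $z$, the function $r_z$ is then constant, positive,
and tends to $0$. This is impossible.
\end{proof}

\subsection{The distance along a line}

\begin{propo}\label{prop:C11}
For every line $L$ and every point $y$, the function $r=r_y\circ L$ is of class
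$C^{1,1}$ where it is positive, and $0\le r''\le C/r$.
\end{propo}

\begin{proof}
We know that $r$ is convex, so it suffices to bound its second differences. The
idea is to regard them as functions of $y$. Let $x=L(0)$, and define on
$(Z_x,D^x)$
\begin{equation}\label{eq:Fs}
F_s(y)=\frac{D(L(s),y)}{D(x,y)}=\abs{s}\,D^x(y,L(s)) .
\end{equation}
This function is $\abs{s}$-Lipschitz and $F_s(\xi)=1$. Let $s>0$. By Proposition
\ref{prop:green} applied to $Z_x$, the function $h=G(F_s)+G(F_{-s})$ is harmonic
on $B(\xi,1/(2s))$. It vanishes at $\xi$. On $B(\xi,R)$, for $R\le1/(2s)$, we have
\[ h=F_s+F_{-s}-2+O(s^2R^2),\qquad F_s+F_{-s}-2\ge0 . \]
Let $M(R)$ be the supremum of $\abs{h}$ on this ball. Lemma \ref{lem:harnack}
gives
\[ M(R)\le\tfrac12A^{-2}M(AR)+Cs^2R^2 \]
when $AR\le1/(2s)$. Since $M(1/(2s))\le C$, we get $M(R)\le Cs^2R^2$ by
induction. As $D^x(y,\xi)=1/r(0)$, this means that
$r(s)+r(-s)-2r(0)\le Cs^2/r(0)$ for $s<r(0)/2$.
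\end{proof}

Suppose that two $v$-lines pass through $x$. Following one up to $x$ and then the
other gives a $v$-line, because $\ps{\varphi,v}$ is $1$-Lipschitz. By Proposition
\ref{prop:C11}, the derivative of $\log r_y$ at $x$ is therefore the same along
all $v$-lines. Being a uniform limit of difference quotients, it depends
continuously on $x$, $y$, $v$, the view and the chart. It is linear in $v$ for
almost every $x$, hence for all $x\ne y$. We have thus defined everywhere a
continuous gradient
\[ p(x,y)=\nabla\log r_y(x)\in V,\qquad p(x,\xi)=0 . \]
For almost every $x$, the map $p(x,\cdot)$ is $\varphi_x-\varphi_x(\xi)$. Since
flatness passes to limits, \emph{$p(x,\cdot)$ is a flat chart of $(Z_x,D^x)$ for
every $x\in Z_\xi$}.

Lemma \ref{lem:rep} transfers these properties of the distance to all harmonic
functions.

\begin{lemma}\label{lem:reg}
There is a non-decreasing function $\sigma$, depending only on $\rho$ and tending
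to $0$ at $0$, with the following property. If $h$ is harmonic on $B(y,4R)$ and
$\abs{h}\le M$, then on $B(y,R)$ it has a continuous gradient, and
\[ \abs{\nabla h(x)-\nabla h(x')}\le\frac MR\,\sigma\!\left(\frac{D(x,x')}{R}\right),
\qquad\abs{(h\circ L)''}\le\frac{CM}{R^2} \]
for every line $L$. \qed
\end{lemma}

Letting $R\to\infty$, we see that a Lipschitz harmonic function on $Z_\xi$ is an
affine function of $\varphi$. In particular \emph{the flat chart of $(Z_\xi,D)$
is unique up to an affine isometry}.

\subsection{Flows}

\begin{propo}\label{prop:flow}
Through each point passes exactly one $v$-line $L$. Along it,
\begin{equation}\label{eq:hess}
\abs{(\log r_y\circ L)''(s)}\le C\abs{p(L(s),y)}^2 .
\end{equation}
\end{propo}

\begin{proof}
Write $p=p_vv+p^\perp$, with $p^\perp$ orthogonal to $v$. We first show that
\begin{equation}\label{eq:hess2}
r''\le Cr\abs{p^\perp}^2,\qquad r=r_y\circ L,
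\end{equation}
for all lines $L$ in the support of $N_v$ and all $y$. By continuity and
invariance of $N_v$, it suffices to do so at time $0$ for $N_v$-almost every $L$.

We may assume that $r''(0)$ exists for a countable dense set of points $y$. Let
$x=L(0)$, let $F_s$ be as in \eqref{eq:Fs}, and regard $p=p(x,\cdot)$ as the
chart of $Z_x$. The functions $(G(F_s)-sp_v)/s^2$ are harmonic on balls which
exhaust $Z_x$ as $s\to0$. By Proposition \ref{prop:C11} they are $O(R^2)$ on
$B(\xi,R)$. They converge on a dense set, hence everywhere. So for all $y$,
\[ F_s=1+sp_v+\tfrac12s^2u+o(s^2), \]
where $u=r''(0)/r(0)\ge0$, and $u-(Q-1)p_v^2$ is harmonic with quadratic growth.
By Lemma \ref{lem:reg}, applied to large balls, the second derivative of $u$
along the $w$-lines of $Z_x$ is bounded by $C$, for every unit vector $w$.

If $y_1$ and $y_2$ are at times $0$ and $t>0$ on a $v$-line of $Z_x$, then
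\[ \abs{st+\tfrac12s^2(u(y_2)-u(y_1))+o(s^2)}
 =\abs{F_s(y_2)-F_s(y_1)}\le\abs{s}\,t . \]
Using both signs of $s$, we find that $u$ is constant on $v$-lines.

Complete $v$ to an orthonormal basis $(e_i)$. For a test function $\psi$,
integration by parts along lines gives
\[ \int\psi\,\Delta r_y\,d\mu=\sum_i\int\psi(L(0))\,(r_y\circ L)''(0)\,dN_{e_i}(L) . \]
All the second derivatives are non-negative. By Proposition \ref{prop:green}, the
conditional expectation of $u(y)$ given $L(0)=x$ is therefore at most
$(Q-1)\abs{p(x,y)}^2$. For almost every $x$ this holds for all $y$, by
continuity. Consequently, for almost every $L$, the function $u$ vanishes on
$\{p=0\}$. Being constant on $v$-lines, it vanishes on $\{p^\perp=0\}$. Any point
$y$ is joined to this set by a segment of length $\abs{p^\perp(y)}$ of a $w$-line,
which ends at a minimum of $u$. So $u\le C\abs{p^\perp}^2$, which is
\eqref{eq:hess2}.

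Since $r\abs{p}\le1$, it follows that $rr''\le C(1-r'^2)$. Let $L$ be in the
support of $N_v$, let $L'$ be any $v$-line with $L'(0)=L(0)$, and take $y=L'(t)$
with $t>0$. Then $r(s)=t-s$ for $s\le0$. The function $1-r'^2$ vanishes at $0$
and satisfies $\abs{(1-r'^2)'}\le2C(1-r'^2)/r$. By Gr\"onwall's lemma it vanishes
as long as $r>0$. Hence $r(t)=0$, that is $L(t)=L'(t)$. Negative times are
symmetric. This proves uniqueness, and \eqref{eq:hess} follows from
\eqref{eq:hess2}.
\end{proof}

For $a=tv\in V$ we put $\tau_a(x)=L(t)$, where $L$ is the $v$-line with $L(0)=x$.
By uniqueness, $\tau_a(x)$ depends continuously on $a$, $x$, the view and the
chart. For each $a$, the maps $\tau_{ta}$ form a flow which preserves $\mu$.

\begin{lemma}\label{lem:erg}
A measurable function on $Z_\xi$ which is invariant under all the $\tau_a$ is
constant almost everywhere. Moreover $k\ge2$.
\end{lemma}

\begin{proof}
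We may assume that the function $W$ is bounded. By Proposition \ref{prop:green},
$w_{y,R}-w_{y,R'}=\Delta g$, where $g$ is a smooth compactly supported function
of $r_y$, constant near $y$. By Proposition \ref{prop:C11}, $\partial_{e_i}g$ is
Lipschitz along the $e_i$-lines, and $\Delta g=\sum_i\partial_{e_i}^2g$. As the
flows preserve $W\,d\mu$, we get $\int W\Delta g\,d\mu=0$. So
$\int W\,w_{y,R}\,d\mu$ does not depend on $R$. Letting $R\to0$, it equals
$cW(y)$ at every Lebesgue point. By \eqref{eq:weights} it does not depend on $y$.

If $k=1$, the continuous map $x\mapsto\tau_{-\varphi(x)}(x)$ is invariant, hence
constant. Then $Z_\xi$ is a line, whereas $Q>1$.
\end{proof}

\section{The transport}
\label{sec:transport}

A \emph{gauge} is a view $(\xi,\eta,D)$ together with a flat chart
$\varphi:Z_\xi\to V$ such that $\varphi(\eta)=0$. It determines the metric
$D^*=D^\eta$ on $Z_\eta$, its flat chart $\varphi^*=p(\eta,\cdot)$ and the flows
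$\tau_a^*$. For distinct points $x\in Z_\xi$ and $y\in Z_\eta$ we write
\[ \abs{x}=D(x,\eta),\qquad\abs{y}=D^*(y,\xi),\qquad
e^{\Phi(x,y)}=\frac{D(x,y)}{D(\eta,y)}=\frac{D^*(x,y)}{D^*(x,\xi)} . \]
Then $\abs{e^\Phi-1}\le\abs{x}\abs{y}$. Derivatives in $x$ are taken in the chart
$\varphi$, and derivatives in $y$ in the chart $\varphi^*$. The gradient of $\Phi$
in $x$ is $p$. We denote by $q$ its gradient in $y$. We have
$\abs{p}\le e^{-\Phi}\abs{y}$ and $\abs{q}\le e^{-\Phi}\abs{x}$.

The function $G(e^\Phi)$ is harmonic in each variable. Taking difference
quotients, we see that $e^{(2-Q)\Phi}p$ is harmonic in $y$ and that
$e^{(2-Q)\Phi}q$ is harmonic in $x$. By Lemmas \ref{lem:rep} and \ref{lem:reg},
the mixed derivatives of $\Phi$ exist and are jointly continuous. Since
$p(x,\cdot)$ is a flat chart for $D^x$, they have the form
\begin{equation}\label{eq:U}
\partial^y_wp=e^{-2\Phi}\,Uw,\qquad\partial^x_vq=e^{-2\Phi}\,U^{T}v,
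\end{equation}
where $U=U(x,y)$ is an orthogonal transformation of $V$. We call $U$ the
\emph{transport}.

By definition of $\varphi^*$ we have $U(\eta,y)=I$. The map $q(\cdot,\xi)$ is a
flat chart of $Z_\xi$, so an affine function of $\varphi$. It vanishes at $\eta$,
where its differential is $I$. Therefore
\begin{equation}\label{eq:axes}
q(\cdot,\xi)=\varphi,\qquad U(x,\xi)=U(\eta,y)=I ,
\end{equation}
and the two variables play symmetric roles.

Let us replace the base points $(\eta,\xi)$ by $(x_1,y_1)$. As the new chart on
$Z_{y_1}$ we take $q(\cdot,y_1)-q(x_1,y_1)$. The function $\Phi$ changes by a
function of $x$ plus a function of $y$, so the chain rule gives the new transport
\begin{equation}\label{eq:change}
U_1(x,y)=U(x,y_1)^{-1}\,U(x,y)\,U(x_1,y)^{-1}\,U(x_1,y_1) .
\end{equation}

Some of the regularity of $U$ comes from harmonicity alone.

\begin{lemma}\label{lem:partial}
When $\abs{x}\abs{y}<1/8$, the vector $U^Tv$ is $C\abs{y}$-Lipschitz along the
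$v$-lines in $x$, and $Uw$ is $C\abs{x}$-Lipschitz along the $w$-lines in $y$.
Moreover $U(x,y)\to I$ as $\abs{x}\abs{y}\to0$, uniformly over all gauges.
\end{lemma}

\begin{proof}
On the ball $\abs{x}<1/(2\abs{y})$, the function $h=e^{(2-Q)\Phi}q(\cdot,y)$ is
harmonic and bounded by $C/\abs{y}$. Its derivative is
\[ \partial_vh=e^{(2-Q)\Phi}\left(e^{-2\Phi}U^Tv+(2-Q)\ps{p,v}q\right). \]
By Lemma \ref{lem:reg}, this is $C\abs{y}$-Lipschitz along $v$-lines, and it tends
uniformly to $v$ as $\abs{x}\abs{y}\to0$. Along these lines the derivatives of
$\Phi$, $\ps{p,v}$ and $q$ are respectively $O(\abs{y})$, $O(\abs{y}^2)$ and $O(1)$.
The assertions follow, using the symmetry between $x$ and $y$.
\end{proof}

This does not control the rotation of $U$ around the direction of motion. For
that we need the geometry of $X$. The following estimate is proved in section
\ref{sec:reg}.

\begin{propo}\label{prop:lip}
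In every gauge, $\abs{U(x,y)-I}\le C\abs{x}\abs{y}$ when $\abs{x}\abs{y}\le1/2$.
\end{propo}

It leads to an equation with constant coefficients.

\begin{propo}\label{prop:structure}
For almost every $\xi$, given a flat chart $\varphi:Z_\xi\to V$, there is a
bilinear map $\mathcal R:V\times V\to\mathfrak{so}(V)$ such that
\[ \partial^x_vU=\mathcal R(v,p)\,U \]
along every $v$-line, in every gauge whose chart is a translate of $\varphi$.
\end{propo}

\begin{proof}
By \eqref{eq:change} and Proposition \ref{prop:lip}, for $x'$ close to $x$,
\[ \abs{U(x',y)U(x,y)^{-1}-U(x',y_1)U(x,y_1)^{-1}}\le C\,D(x,x')\,D^x(y,y_1) . \]
Taking $y_1=\xi$ shows that $U(\cdot,y)$ is locally Lipschitz. For almost every
$x$ it is then differentiable at $x$ for all $y$, and
\[ \Omega_x(y)=\left(v\mapsto(\partial^x_vU)\,U^{-1}\right) \]
defines a $C$-Lipschitz function of $y\in Z_x$ which vanishes at $\xi$. By
\eqref{eq:change}, it does not depend on $\eta$. Changing $\xi$ modifies it only
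by an additive constant, once the targets of the two charts of $Z_x$ are
identified. So $x\mapsto\Omega_x$ is a measurable $\Gamma$-equivariant family of
Lipschitz functions, defined up to constants.

For a view of $Z_x$ based at $y$, consider the uniform distance on the unit ball
between $\Omega_x$, rescaled like the metric, and the affine functions of the
chart. By Theorem \ref{th:cheeger} it tends to $0$ along almost every orbit of the
geodesic flow. By Lemma \ref{lem:stat} it vanishes almost everywhere. Hence, for
almost every $x$, there is a bilinear map $\mathcal R_x$ with
$\Omega_x(y)(v)=\mathcal R_x(v,p(x,y))$.

The function $x\mapsto\mathcal R_x$ on $Z_\xi$ is bounded and measurable. It does
not depend on the scale of $D$, and it is equivariant in $\xi$. By Lebesgue's
theorem, Lemma \ref{lem:stat} applies to its mean oscillation on the unit ball of
a view. So for almost every $\xi$ it is almost everywhere equal to a constant
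$\mathcal R$. The equation now holds along almost every $v$-line, and along all of
them by continuity.
\end{proof}

\section{Proof of the theorems}
\label{sec:proof}

\subsection{Homogeneity}
Fix $\xi$, $D$ and $\varphi$ as in Proposition \ref{prop:structure}.

\begin{propo}\label{prop:homog}
For all $a_1,\dots,a_n\in V$, the distance
$D(\eta,\tau_{a_n}\cdots\tau_{a_1}\eta)$ does not depend on $\eta\in Z_\xi$.
\end{propo}

\begin{proof}
We argue by induction on $n$, the case $n=1$ being clear. Take two base points
$\eta_1,\eta_2$, with the gauges given by $\varphi-\varphi(\eta_j)$. Let
$x_j:[0,n]\to Z_\xi$ be the path from $\eta_j$ which follows the flows of
$a_1,\dots,a_n$, each during one unit of time. In the charts, both paths have the
same image $z(s)$.

Since $k\ge2$, there is a unit vector $v$ such that the open ray $\R_{>0}v$ misses
$z([0,2])$. Put $y_j(t)=\tau_{v/t}\eta_j$ for $t\neq0$, and $y_j(0)=\xi$. This is a
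line of $Z_{\eta_j}$. The distance from $\eta_j$ to $y_j(t)$, for $t>0$, is $1/t$
and decreases at unit rate in the direction $v$. So $p(\eta_j,y_j(t))=-tv$, and
$y_j$ is a $(-v)$-line.

Evaluate $\Phi$, $U$ and $p$ at $(x_j(s),y_j(t))$, in the $j$-th gauge. Where
$x_j(s)\ne y_j(t)$, they satisfy
\[ \partial_s\Phi=\ps{p,\dot z},\qquad
\partial_sU=\mathcal R(\dot z,p)\,U,\qquad
\partial_tp=-e^{-2\Phi}\,Uv, \]
with $\Phi=0$ and $U=I$ at $s=0$, and $p=0$ at $t=0$. This system does not depend
on $j$. It has at most one continuous solution on a rectangle
$[0,S]\times[0,T]$. Indeed, write it in integral form and measure the difference
of two solutions in the supremum norm with weight $e^{-K(s+t)}$: for large $K$ this
norm is at most half of itself.

Suppose first that neither path $x_j$ meets $y_j((0,\infty))$. Then the two
solutions agree for all $t\ge0$. We conclude, because
\[ D(\eta_j,x_j(n))=\lim_{t\to\infty}e^{\Phi(n,t)}/t . \]

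Otherwise choose $T$ such that one of the $x_j$ meets $y_j([0,T])$. Let $s_0$ be
the first time at which this happens, say at the point $y_j(t_0)$. Our choice of
$v$ gives $s_0>2$. The two functions $e^\Phi$ agree on $[0,s_0)\times[0,T]$, so by
continuity both vanish at $(s_0,t_0)$. Hence $x_j(s_0)=\tau_{v/t_0}\eta_j$ for
both values of $j$. We can replace the part of the paths before $s_0$ by this
single segment. There remain at most $n-1$ segments, and the induction hypothesis
applies.
\end{proof}

Let $\mathcal T$ be the group generated by the maps $\tau_a$. By Proposition
\ref{prop:homog}, for any $\eta_1,\eta_2$ the rule $\tau\eta_1\mapsto\tau\eta_2$,
$\tau\in\mathcal T$, defines an isometry between their orbits. By Lemma
\ref{lem:erg}, every non-empty $\mathcal T$-invariant open set has full measure, so
almost every orbit is dense. Thus the isometry group of $Z_\xi$ has an orbit of full
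measure. Its orbits are closed, since $Z_\xi$ is proper, so it is transitive.

An isometry of $Z_\xi$ extends to a M\"obius homeomorphism of $Z$ fixing $\xi$.
Using two different points $\xi$, we see that the M\"obius group of $Z$ is
transitive on ordered pairs of distinct points. We show in section
\ref{sec:rigidity} that $\rho$ is then symmetric.

\subsection{Conclusion}
\label{sub:end}
This proves Theorem \ref{th:PI} when $Q>1$. A Poincar\'e inequality makes $Z$
connected, so the only other case is $Q=1$, with $Z$ of topological dimension $1$.
Bonk and Kleiner \cite{BK04} proved that $\rho$ then acts cocompactly on a convex
copy of $\HH^2$.

For Theorem \ref{th:main} we need another result of theirs.

\begin{theorem}[{\cite[Th. 1.3]{BK05}}]
Let $Z$ be a compact Ahlfors $Q$-regular space whose Ahlfors regular conformal
dimension is $Q>1$. If $Z$ admits a uniformly quasi-M\"obius action without global
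fixed point which is cocompact on distinct triples, then $Z$ is $Q$-Loewner.
\end{theorem}

Suppose that $Q=\delta(\rho)=\Cdim(\Gamma)$. If $Z$ were totally disconnected,
$\Gamma$ would be virtually free and we would have $\Cdim(\Gamma)=0<Q$. So the
topological dimension of $Z$ is at least $1$, and $Q\ge1$. The case $Q=1$ is again
covered by \cite{BK04}. If $Q>1$, then $Z$ is $Q$-Loewner, so it satisfies a
Poincar\'e inequality with exponent $Q$ \cite[Section 5]{HK}. Theorem \ref{th:PI}
applies.

\section{Regularity of the transport}
\label{sec:reg}

We prove Proposition \ref{prop:lip}, using only the results which precede it. We
follow three segments which close up in the chart. Seen from $X$, the two ends of
this path are very close to each other, and this makes a cross-ratio very close to
$1$.

\subsection{Angles}
Fix a gauge and let $m$ be its center.

\begin{lemma}\label{lem:angles}
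Let $x\in Z_\xi$ and $y\in Z_\eta$.
\begin{enumerate}
\item If $L$ is a line of $Z_\xi$ with $L(0)=\eta$, and
$D(x,L(\pm\frac12))\le\frac12+\varepsilon^2$, then
$\angle_m(x,\eta)\le C\varepsilon$.
\item If $\theta=\angle_m(x,\eta)+\angle_m(y,\xi)\le1$, then
$\abs{\Phi(x,y)}\le C\theta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $\varepsilon$ is small. By Theorem \ref{th:bourdon}, the
circle $L\cup\{\xi\}$ bounds a hyperbolic plane in $X$. In the half-plane model, $m$
is the point $i$. Let $z_\pm=L(\pm\frac12)$. Then $d_m(z_\pm,\xi)=2/\sqrt5$. In the
space of directions at $m$, the direction of $\eta$ is the midpoint of those of
$z_\pm$, at distance $\alpha$ from each, where $\sin(\alpha/2)=1/\sqrt5$. By
\eqref{eq:angle},
\[ \sin\left(\tfrac12\angle_m(x,z_\pm)\right)\le D(x,z_\pm)\,d_m(x,\xi)\,d_m(z_\pm,\xi)
\le\frac{1+2\varepsilon^2}{\sqrt5} . \]
So $\angle_m(x,z_\pm)\le\alpha+C\varepsilon^2$. The completed space of directions is
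$\cat{1}$ \cite[Th. II.3.19]{BH} and $\alpha<\pi/2$, whence
\[ \cos\angle_m(x,\eta)\ge\frac{\cos\angle_m(x,z_+)+\cos\angle_m(x,z_-)}{2\cos\alpha}
\ge1-C\varepsilon^2 . \]

(2) The number $e^{\Phi(x,y)}$ is the quotient of $d_m(x,y)\,d_m(\eta,\xi)$ by
$d_m(x,\xi)\,d_m(\eta,y)$. The four corresponding angles are at least $\pi-\theta$.
By \eqref{eq:angle}, the four factors lie between $\cos(\theta/2)$ and $1$.
\end{proof}

\subsection{Small triangles}

\begin{lemma}\label{lem:triangle}
Let $a,b,a',b'\in V$ have norm at most $\varepsilon\le1/100$. Then
\[ \left|\ps{a,\left(U(\tau_b\tau_a\eta,\tau^*_{b'}\tau^*_{a'}\xi)-I\right)a'}\right|
\le C\varepsilon^4 . \]
\end{lemma}

\begin{proof}
We may assume that $a$ and $a'$ are non-zero. Put
\[ x_2=\tau_b\tau_a\eta,\quad x_3=\tau_{-a-b}\,x_2,\qquad
y_2=\tau^*_{b'}\tau^*_{a'}\xi,\quad y_3=\tau^*_{-a'-b'}\,y_2 . \]
Then $\varphi(x_3)=0$ and $\varphi^*(y_3)=0$. We estimate $\Phi(x_3,y_3)$ in two ways.

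Let $\abs{y}\le2$. We have $q(\eta,y)=0$, and we integrate \eqref{eq:U} along the
three segments from $\eta$ to $x_3$. On them $\Phi=O(\varepsilon\abs{y})$. By Lemma
\ref{lem:partial}, we may freeze $U$ at $\eta$ on the first segment, and at $x_2$ on
the two others. This gives
\begin{equation}\label{eq:q3}
q(x_3,y)=\left(I-U(x_2,y)^T\right)a+O(\varepsilon^2\abs{y}) .
\end{equation}
Now integrate \eqref{eq:q3} along the three segments from $\xi$ to $y_3$, whose
vectors add up to $0$. Freezing $U$ at $\xi$ and at $y_2$ in the same way, we get
\begin{equation}\label{eq:Phi3}
\Phi(x_3,y_3)=\ps{a,(U(x_2,y_2)-I)a'}+O(\varepsilon^4) .
\end{equation}

On the other hand let $y(t)$ be the $a/\abs{a}$-line of $Z_\eta$ with $y(0)=\xi$. For
$\abs{t}\le2$, Lemma \ref{lem:partial} gives $U(x_2,y(t))a=a+O(\varepsilon^2)$. Since
$U$ is orthogonal, the same holds for $U^T$. So $q(x_3,y(t))=O(\varepsilon^2)$ by
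\eqref{eq:q3}. By \eqref{eq:hess}, applied in $Z_\eta$, the second derivative of
$t\mapsto\Phi(x_3,y(t))$ is $O(\varepsilon^4)$. This function vanishes at $t=0$, and so
does its derivative, because $q(x_3,\xi)=\varphi(x_3)=0$. Hence
$\Phi(x_3,y(\pm2))=O(\varepsilon^4)$.

The formula $L(s)=y(1/s)$, with $L(0)=\eta$, defines a line of $Z_\xi$. We have just
shown that $D(x_3,L(\pm\frac12))=\frac12+O(\varepsilon^4)$. The first part of Lemma
\ref{lem:angles} gives $\angle_m(x_3,\eta)\le C\varepsilon^2$. By symmetry
$\angle_m(y_3,\xi)\le C\varepsilon^2$. The second part then gives
$\Phi(x_3,y_3)=O(\varepsilon^4)$, and we compare with \eqref{eq:Phi3}.
\end{proof}

\subsection{Blowing up}
We finish with a scaling argument of the kind used for Schauder estimates.

\begin{proof}[Proof of Proposition \ref{prop:lip}]
For $r\le1/2$, let $\omega(r)$ be the supremum of $\abs{U(x,y)-I}$ over all gauges and
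all points with $\abs{x}\abs{y}\le r$. By Lemma \ref{lem:partial}, $\omega(r)\to0$ as
$r\to0$. Suppose that $\omega(r)/r$ is unbounded. Then there is a sequence $r_n\to0$
such that, with $\omega_n=\omega(r_n)$,
\[ \frac{\omega_n}{r_n}\to\infty,\qquad
\frac{\omega(r)}{r}\le2\,\frac{\omega_n}{r_n}\quad\text{for }r_n\le r\le\tfrac12 . \]
Choose gauges and points with $\abs{x_n}\abs{y_n}\le r_n$ and
$\abs{U(x_n,y_n)-I}\ge\omega_n/2$. Multiplying $D$ by a constant divides $D^*$ by this
constant and does not change $U$. So we can assume that $\abs{x_n}$ and $\abs{y_n}$ are
at most $\varepsilon_n=\sqrt{r_n}$.

Dilate the two pointed spaces $Z_{\xi_n}$ and $Z_{\eta_n}$, and their charts, by
$1/\varepsilon_n$. By compactness, applied to each of them separately, we may assume
that they converge to two views $Y$ and $Y^*$, together with their charts and their
flows. Consider
\[ \Theta_n=(U-I)/\omega_n . \]
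By the choice of $r_n$, these functions are uniformly bounded on bounded subsets of the
dilated spaces. The function $e^{(2-Q)\Phi}p(x,\cdot)-\varphi^*$ is harmonic and
vanishes at $\xi_n$. On such subsets its gradient is
\[ U-I+O(\abs{x}\abs{y})=\omega_n(\Theta_n+o(1)) . \]
By Lemma \ref{lem:reg}, the $\Theta_n$ are equicontinuous in $y$, up to an error which
tends to $0$. The same holds in $x$. So a subsequence converges to a continuous function
$\Theta:Y\times Y^*\to\mathrm{End}(V)$. It is not identically zero, and by
\eqref{eq:axes} it vanishes when $x$ or $y$ is the base point.

Since $r_n=o(\omega_n)$, Lemma \ref{lem:partial} gives, for all $a,a'\in V$,
\begin{equation}\label{eq:lim1}
\Theta(\tau_ax,y)^Ta=\Theta(x,y)^Ta,\qquad\Theta(x,\tau^*_{a'}y)\,a'=\Theta(x,y)\,a' .
\end{equation}
Write
\[ \Theta[x,x';y,y']=\Theta(x',y')-\Theta(x',y)-\Theta(x,y')+\Theta(x,y) . \]
Fix $(x,y)\in Y\times Y^*$, and apply Lemma \ref{lem:triangle} in gauges based at points
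which converge to $x$ and $y$. On bounded subsets of the dilated spaces, $\Phi\to0$ and
$U\to I$. So the new metrics and charts have the same limits as the old ones, up to
translations, and the new flows have the same limits too. By \eqref{eq:change},
$(U_1-I)/\omega_n$ converges to $\Theta[x,\cdot\,;y,\cdot\,]$. Using again
$r_n=o(\omega_n)$, we obtain
\[ \ps{a,\Theta[x,\tau_b\tau_ax;y,\tau^*_{b'}\tau^*_{a'}y]\,a'}=0 \]
for all $a,b,a',b'\in V$. By \eqref{eq:lim1}, the first and third entries can be
replaced by $\tau_ax$ and $\tau^*_{a'}y$. These points are arbitrary, whatever $a$ and
$a'$ are. Therefore
\[ \Theta[x,\tau_bx;y,\tau^*_{b'}y]=0\qquad\text{for all }x,y,b,b' . \]

Thus the continuous function $\Theta(\cdot,\tau^*_{b'}y)-\Theta(\cdot,y)$ is invariant
under all the flows of $Y$. By Lemma \ref{lem:erg} it is constant, hence zero. Then
$\Theta(x,\cdot)$ is invariant under all the flows of $Y^*$, hence zero as well. This is
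a contradiction.
\end{proof}

\section{The homogeneous case}
\label{sec:rigidity}

Let $H$ be the group of M\"obius homeomorphisms of $Z$. We have seen in section
\ref{sec:proof} that it is $2$-transitive. It remains to deduce that $\rho$ is
symmetric.

The M\"obius maps which send a given triple into a compact set of triples are uniformly
bi-Lipschitz. So $H$ is locally compact and acts properly on distinct triples. The image
of $\Gamma$ is therefore a uniform lattice in $H$. It follows that $H$ is a non-amenable
hyperbolic locally compact group, with boundary $Z$. We use the following
classification.

\begin{theorem}[{\cite[Th. D and Th. 8.1]{CCMT}}]
Let $H$ be a non-amenable hyperbolic locally compact group whose boundary is connected.
If $H$ is $2$-transitive on its boundary, then its quotient by its maximal compact normal
subgroup is the group of isometries, or of orientation-preserving isometries, of a rank
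one symmetric space $\HH$ of non-compact type.
\end{theorem}

A compact normal subgroup acts trivially on the boundary, so here it is trivial. We can
thus identify $Z$ with $\partial\HH$, equivariantly. Normalize $\HH$ so that its largest
sectional curvature is $-1$, and let $d_0$ be one of its Bourdon metrics.

The group $H$ is M\"obius for both metrics. So there is a continuous positive cocycle $j$
such that
\[ d(gx,gy)^2=j(g,x)\,j(g,y)\,d(x,y)^2, \]
and a similar cocycle $j_0$ for $d_0$. Let $P$ be the stabilizer of a point. At this
point, $\log j$ and $\log j_0$ are continuous homomorphisms from $P$ to $\R$. Such
homomorphisms form a line, so $j=j_0^\beta$ on $P$ for some $\beta\in\R$. As $Z=H/P$,
there is a continuous positive function $\lambda$ on $Z$ with
$j(g,x)=j_0(g,x)^\beta\lambda(gx)/\lambda(x)$. The function
\[ \frac{d(x,y)^2}{\lambda(x)\,\lambda(y)\,d_0(x,y)^{2\beta}} \]
is $H$-invariant, hence constant. In particular $\beta>0$, and $d$ is bi-Lipschitz to
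$d_0^\beta$. Both $d$ and $d_0$ have non-constant rectifiable curves, whereas a metric
raised to a power less than $1$ has none. So $\beta=1$, and the identification
$\partial\HH\to Z$ is M\"obius.

By Theorem \ref{th:bourdon} it extends to an isometric embedding $\HH\to X$. The image is
convex. It is the union of the geodesics with endpoints in $Z$, so $\Gamma$ preserves it
and acts cocompactly on it. Hence $\rho$ is symmetric. \qed

\end{document}
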